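\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\PLS}{\mathsf{PLS}}
\newcommand{\CLS}{\mathsf{CLS}}
\newcommand{\PPA}{\mathsf{PPA}}
\newcommand{\PPAD}{\mathsf{PPAD}}
\newcommand{\Eig}{\textup{\textsc{Eig}}}
\newcommand{\Iter}{\textup{\textsc{Iter}}}
\newcommand{\Tucker}{\textup{\textsc{Tucker}}}

\title{Eigenvectors of Symmetric Tensors:\\ $\PPA\cap\PLS$-Completeness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
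\maketitle

\begin{abstract}
We study the problem of computing \emph{any} approximate real eigenvector of a symmetric tensor of order $k$, i.e., a stationary point of a form of degree $k$ on the unit sphere of $\R^N$, with the tolerance given in binary. A solution always exists, so the known NP-hardness results for tensor eigenvalues do not apply. We prove that the problem is complete for $\PPA\cap\PLS$ for every odd $k\ge5$, and complete for $\PLS$ for every even $k\ge4$. When $N$ is restricted to be odd, it is $\CLS$-complete for every $k\ge3$. One case is not classified exactly: for $k=3$ and even $N$, we prove $\CLS$-hardness and membership in $\PPA\cap\PLS$. In one step of the reductions, box constraints are replaced by polynomial penalties, and approximate stationarity is transferred back. The main component is a quartic polynomial whose stationary points simulate an arbitrary, possibly non-conservative, force field unless they solve a given $\PLS$ instance. To our knowledge, this gives the first complete problem for $\PPA\cap\PLS$ whose input contains no circuit.
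\end{abstract}

\section{Introduction}
Real eigenvectors of symmetric tensors \cite{lim,qi} arise in low-rank approximation, blind source separation and hypergraph spectra. They are also the stationary points of one of the simplest problems in manifold optimization,
\begin{equation}\label{prob}
\min\{p(x):\ x\in\R^N,\ \|x\|=1\},
\end{equation}
where $p(x)=\mathcal T(x,\dots,x)$ is the form defined by a symmetric tensor $\mathcal T$ of order $k$. Indeed, the Riemannian gradient is $\grad p(x)=\nabla p(x)-kp(x)x=k(\mathcal Tx^{k-1}-p(x)x)$.

In this paper we consider the following search problem, for fixed $k$.
\begin{quote}
$\Eig_k$: given $N$ in unary, a rational form $p$ of degree $k$ on $\R^N$, and a rational $\epsilon>0$ in binary, find a nonzero $x\in\mathbb Q^N$ with $\|\grad p(x/\|x\|)\|\le\epsilon$.
\end{quote}
Minima, maxima and saddle points are all accepted.

Many algorithms address this problem, including the shifted power method \cite{km} and retraction-free penalty methods \cite{xlt,ahd}. Their worst-case bounds, where available, are polynomial in $1/\epsilon$, whereas for $k=2$ time polynomial in $\log(1/\epsilon)$ suffices. Hillar and Lim \cite{hl} proved NP-hardness for extreme eigenvalues and for eigenvectors with a \emph{prescribed} eigenvalue. Ahmadi and Hall \cite{ah} proved NP-hardness results for critical points of unconstrained polynomials. Such results cannot extend to the total problem $\Eig_k$ unless $\mathsf{NP}=\mathsf{coNP}$ \cite{mp}.

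The closest results concern subclasses of total search problems. Computing a KKT point on a box is complete for $\CLS=\PPAD\cap\PLS$ \cite{fghs}, even for polynomials of degree five \cite{br} or two \cite{qp}, and even with coefficients in unary \cite{dfi}. These constructions use the boundary of the box, which the sphere lacks. Computing a stationary point in $\R^2$ is $\PLS$-complete \cite{hz}, but there the function is given by a program. The class $\PPA\cap\PLS$ has a complete problem on graphs described by circuits \cite{ishizuka}. This leads to the following question:

\medskip
\emph{Can some eigenvector of a symmetric tensor be computed in polynomial time, and if not, which existence principle characterizes the problem?}
\medskip

Our main contributions are as follows.

\paragraph{Classification by order and dimension.}
We establish the entries of Table~\ref{tab}. The answer depends on the parity of both $k$ and $N$. In particular, $\Eig_k$ has no polynomial-time algorithm for any $k\ge3$ unless $\CLS=\mathsf{FP}$. For odd $k\ge5$ it captures exactly the problems that are solvable both by local search and by a parity argument.

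\paragraph{Simulation of vector fields by polynomial gradients.}
We construct a quartic polynomial that, when coupled linearly to a parameter $t$, exerts a prescribed force $\varphi(t)$ at all of its stationary points, apart from those that solve a local search instance. The field $\varphi$ need not be a gradient. This lets us realize a Borsuk--Ulam instance as the gradient field of an explicit form.

\paragraph{Notation.}
$\|\cdot\|$ is the Euclidean norm, and $\|G\|_1$ is the sum of the absolute values of the coefficients of a polynomial $G$. For a symmetric matrix $B$ with entries at least $1$, let $Q_B(\xi)=\sum_{i,l}B_{il}|\xi_i|^2|\xi_l|^2$, so that $Q_B(\xi)\ge\|\xi\|^4$. A function is \emph{efficient} if its values at rational points can be approximated to any number of bits in polynomial time, and bounds on its magnitude and Lipschitz constant are given in binary. It is \emph{efficiently smooth} if its gradient is also efficient. See \cite{pap,fghs} for the complexity classes.

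All constructions run in polynomial time. ``Small enough'' means smaller than a product of fixed powers of earlier parameters and a factor $2^{-\mathrm{poly}}$; ``large enough'' is analogous. Hence all parameters have polynomial bit length. When a solution is decoded from a real point, we use a rational approximation of that point. This changes a tolerance by a constant factor or requires testing adjacent grid cells.

\begin{table}[h]
\centering
\caption{Complexity of $\Eig_k$ proved in this paper.}\label{tab}
\begin{tabular}{l|c|c}
\toprule
\textbf{Order}&\textbf{$N$ odd}&\textbf{$N$ even, or unrestricted}\\
\midrule
$k=3$&$\CLS$-complete&$\CLS$-hard, in $\PPA\cap\PLS$\\
even $k\ge4$&$\CLS$-complete&$\PLS$-complete\\
odd $k\ge5$&$\CLS$-complete&$(\PPA\cap\PLS)$-complete\\
\bottomrule
\end{tabular}
\end{table}

\section{Methodology \& the Simulating Quartic}
Building on \cite{xlt}, Aybat, Hu and Deng \cite{ahd} remove an orthogonality constraint in three steps. They replace it by a smooth penalty, add a norm bound that they prove inactive, and convert approximate stationary points of the new problem into those of the original one. We use the idea of a penalty that preserves approximate stationarity in Lemma~\ref{l:box}. The cubic
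\[
A(t)=t(3-t^2)/2,
\]
which coincides with the scalar case of their dissolving operator, appears in two of our proofs, because its derivative vanishes at $\pm1$.

\begin{defi}
A point $x\in[-1,1]^n$ is \emph{$\eta$-KKT} for $G$ if, for every $i$,
\[
x_i>-1+\eta\ \Rightarrow\ \partial_iG(x)\le\eta,\qquad
x_i<1-\eta\ \Rightarrow\ \partial_iG(x)\ge-\eta.
\]
A rational polynomial of degree at most four is \emph{admissible} if it has no monomial $x_i^3$ and all its quartic monomials have the form $x_i^2x_l^2$, where $i=l$ is allowed.
\end{defi}

We rely on the following published results.

\begin{fact}[\cite{fghs,qp}]\label{f:qp}
$\CLS=\PPAD\cap\PLS$. Finding an $\eta$-KKT point of a polynomial of fixed degree, with $\eta$ in binary, is in $\CLS$. It is $\CLS$-hard for quadratics.
\end{fact}
Moving coordinates within $\eta$ of the boundary onto the boundary converts our KKT notion into the one used in these papers.

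\begin{fact}[\cite{morioka}]\label{f:iter}
Let a circuit define a map $S$ of $\{1,\dots,J\}$ to itself with $S(1)>1$. Call $v$ \emph{active} if $S(v)>v$. The problem \Iter{} of finding an active $v$ with $S(v)$ inactive is $\PLS$-complete.
\end{fact}

\begin{fact}[\cite{abb}]\label{f:tucker}
Let a circuit label a square grid by $\{\pm1,\pm2\}$, with opposite labels at antipodal boundary points. The problem \Tucker{} of finding two vertices of one cell with opposite labels is $\PPA$-complete.
\end{fact}
Consequently, given one instance of each, solving \emph{either} of them is hard for $\PPA\cap\PLS$.

\begin{fact}[\cite{gh}]\label{f:hairy}
For a class of tangent fields on even-dimensional spheres that are polynomial-time computable and have Lipschitz constants of polynomial bit length, finding an approximate zero is in $\PPAD$. The dimension may be part of the input.
\end{fact}

\subsection{Dissolving box constraints}
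The first lemma replaces a box problem by an unconstrained quartic with a prescribed leading form. It applies to \emph{all} stationary points, under every linear perturbation.

\begin{lemma}\label{l:box}
Let $G$ be admissible on $\R^n$, $\Gamma\ge\max\{1,\|G\|_1\}$ and $\eta\in(0,1)$. There is a polynomially bounded $d_0$ such that, for every $d\ge d_0$ and every rational $d\times d$ matrix $B$ as above, one can construct $\delta>0$ and an admissible polynomial
\[
F=KQ_B+C,\qquad K\ge1,\quad \deg C\le3,
\]
with the following property. Suppose $b\in\R^n$, $\beta=\|b\|_1$, $\xi=(x,\xi')\in\R^n\times\R^{d-n}$, and $\|\nabla F(\xi)+(b,0)\|\le\delta$.
\begin{enumerate}
\item[(i)] If $\beta\le\Gamma$, the projection $\bar x$ of $x$ onto $[-1,1]^n$ is $\eta$-KKT for $G+\ip b\cdot$, and
\[
\|x-\bar x\|_\infty\le\eta,\qquad |F(\xi)-G(\bar x)|\le\eta+\|\nabla G(\bar x)+b\|_1.
\]
\item[(ii)] If $\beta\ge\Gamma$, then $\|x\|_\infty\le2\beta^{1/3}$ and $|F(\xi)|\le50\beta^{4/3}$.
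\end{enumerate}
\end{lemma}
\begin{proof}See Section~\ref{p:box}.\end{proof}

The second lemma encodes a smooth function by an admissible polynomial. Its proof uses the geometrically decreasing gate weights of \cite{krentel,br} and the backpropagation argument of \cite{qp}.

\begin{lemma}\label{l:circuit}
Fix $r$. Given an efficiently smooth $P:[-1,1]^r\to\R$ and $\eta>0$, one can construct an admissible $G(u,z)$ and $\eta'>0$ such that, whenever $u\in[-1,1]^r$ and $z$ is $\eta'$-KKT for $G(u,\cdot)$,
\[
|G(u,z)-P(u)|+\|\nabla_uG(u,z)-\nabla P(u)\|_1+\|\nabla_zG(u,z)\|_1\le\eta.
\]
\end{lemma}
\begin{proof}See Section~\ref{p:circuit}.\end{proof}

\subsection{Simulating a non-conservative force}
Local search instances are used in \cite{fghs,goos} to equip directed paths with a potential, and in \cite{hz} to build periodic hard functions. We need a variant on a cylinder: a periodic function that appears to decrease forever.

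\begin{lemma}\label{l:stair}
From an \Iter{} instance one can construct an efficiently smooth $h:\R\times[-1,1]\to\R$, of period $3J$ in its first argument, such that the following holds with $\kappa=1/(100J^2)$. If $\sigma$ is $\kappa$-KKT for $h(\tau,\cdot)$, then $\partial_\tau h(\tau,\sigma)\le-\kappa$ or $\lfloor(\tau\bmod3J)/3\rfloor$ solves the instance.
\end{lemma}
\begin{proof}See Section~\ref{p:stair}.\end{proof}

Using $h$ with small amplitude and high frequency, as in convex integration, gives our main tool.

\begin{lemma}\label{l:host}
Fix $r\in\{2,4\}$, an \Iter{} instance, and an efficient $\varphi:\R^r\to\R^r$ with $\|\varphi\|\le\Lambda_0$, where $\Lambda_0\ge1$. One can compute $\Lambda_1$ with the following property. For every $T\ge1$ and $\eta\in(0,1)$ there is a polynomially bounded $d_0$ such that, for all $d\ge d_0$ and $B$, one can construct $F=KQ_B+C$ as in Lemma~\ref{l:box}, a linear map $L:\R^d\to\R^r$, and $\delta>0$ as follows. Whenever
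\begin{equation}\label{eq:host}
\|\nabla F(\xi)+L^\top t\|\le\delta,
\end{equation}
either an \Iter{} solution can be computed from $\xi$, or:
\begin{enumerate}
\item[(a)] if $\|t\|\le T$, then $\|L\xi-\varphi(t)\|\le\eta$ and $|F(\xi)|\le\eta$;
\item[(b)] if $\|t\|\ge T$, then $|F(\xi)|+\|t\|\,\|L\xi\|\le\Lambda_1\|t\|^2$.
\end{enumerate}
\end{lemma}
\begin{proof}See Section~\ref{p:host}.\end{proof}

\begin{remark}
The gradient of $F(\xi)+\ip t{L\xi}$ in $t$ is $L\xi$, so (a) prescribes the force on $t$. It will matter that $\Lambda_1$ does not depend on $T$.
\end{remark}

\section{Complexity analysis}
We first state the upper bounds, and then the lower bounds in three scenarios.

\begin{thm}\label{t:member}
For every $k\ge3$, $\Eig_k\in\PLS$. If $k$ is odd, then $\Eig_k\in\PPA$. The restriction of $\Eig_k$ to odd $N$ is in $\CLS$.
\end{thm}
\begin{proof}See Section~\ref{p:member}.\end{proof}

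Multiplying a form by $\|x\|^2$ does not change it on the sphere. It therefore suffices to prove hardness for $k=3,4,5$.

\subsection{Complexity in odd dimension}
\begin{thm}\label{t:cls}
For every $k\ge3$, $\Eig_k$ restricted to odd $N$ is $\CLS$-complete. Its restriction to even $N$ is $\CLS$-hard.
\end{thm}
\begin{proof}See Section~\ref{p:cls} for odd $k$ and Section~\ref{p:pls} for even $k$.\end{proof}

\subsection{Complexity for tensors of even order}
\begin{thm}\label{t:pls}
For every even $k\ge4$, $\Eig_k$ is $\PLS$-complete. An \Iter{} instance reduces to a quartic instance in dimension $6d$, for any chosen $d$ above a polynomial threshold.
\end{thm}
\begin{proof}See Section~\ref{p:pls}.\end{proof}

\subsection{Complexity for tensors of odd order}
\begin{thm}\label{t:main}
For every odd $k\ge5$, $\Eig_k$ is complete for $\PPA\cap\PLS$.
\end{thm}
\begin{proof}See Section~\ref{p:main}.\end{proof}

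\begin{remark}
The proof realizes a \Tucker{} instance as a force field on $S^3$, using two copies of the quartic in Lemma~\ref{l:host}. Because the form is odd, each copy changes sign across a hyperplane, where it creates additional stationary points. We use Theorem~\ref{t:pls} to make each of these solve the \Iter{} instance.
\end{remark}

\subsection{Extension to quartically regularized cubics}
Third-order optimization methods repeatedly minimize a cubic polynomial plus a multiple of $\|\xi\|^4$; see \cite{zc}. Stationarity for this model is already hard at high accuracy.

\begin{coro}
Given a cubic polynomial $C$ and $\epsilon>0$ in binary, finding $\xi$ with $\|\nabla(\|\xi\|^4+C(\xi))\|\le\epsilon$ is $\CLS$-complete.
\end{coro}
\begin{proof}
Hardness follows from Fact~\ref{f:qp} and Lemma~\ref{l:box}, with $b=0$ and all $B_{il}=1$. For membership let $R=\|C\|_1+1$. If $|\xi_i|=\|\xi\|_\infty\ge R$, then $\xi_i\partial_i(\|\xi\|^4+C)\ge|\xi_i|^4$. Hence sufficiently accurate KKT points on $[-2R,2R]^d$ are interior, and Fact~\ref{f:qp} applies.
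\end{proof}

\section{Conclusion}
We determined the complexity of computing an eigenvector of a symmetric tensor for every order $k\ge4$, and for order three in odd dimension. For order three in even dimension, a gap remains between $\CLS$ and $\PPA\cap\PLS$. Our construction multiplies a quartic by a linear form, so it does not reach that case.

\section{Proofs}
\subsection{Proof of Lemma~\ref{l:box}}\label{p:box}
\textbf{Construction.}
Set $\mu=\eta/(100\Gamma)$, $M=600\Gamma/\mu^2$ and $l_0=\lceil\log_{5/4}(1/\mu)\rceil+1$. Choose $m\ge l_0$ with $2^{l_0}(2/3)^{m-l_0}M\le\mu/4$. Introduce variables $y_{i,l}$ for $0\le l\le m$, with $y_{i,0}=x_i$ and the convention $y_{i,m+1}=0$. Define
\[
\Phi(y)=M\sum_{i=1}^n\sum_{l=0}^m(y_{i,l}^2-y_{i,l+1})^2.
\]
List these $n'=n(m+1)$ variables as $y_a$, beginning with $x$. The quartic part of $G+\Phi$ has the form $\sum_{a,c}g_{ac}y_a^2y_c^2$. Put $K=1+\max|g_{ac}|$ and $W_{ac}=KB_{ac}-g_{ac}\ge1$.

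Let $d_0=n'+n'^2$. Introduce a variable $\nu_{ac}$ for each ordered pair, and $d-d_0$ padding variables $\nu_e$. For $D\ge1$ chosen below, put $\xi=(y,\nu/D)$ and $F=G+\Phi+\Psi+\Omega$, where
\[
\Psi=\sum_{a,c}W_{ac}(\nu_{ac}-y_ay_c)^2+\sum_e\nu_e^2,\qquad
\Omega=K\big(Q_B(y,\nu/D)-Q_B(y,0)\big).
\]
Then $F$ is admissible, with quartic part $KQ_B(\xi)$. At the given point, all partial derivatives of $F+\ip bx$ in $(y,\nu)$ are at most $\delta$ in absolute value.

\textbf{Confinement.}
Give $y_{i,l}$ weight $2^l$, give $\nu_{ac}$ the sum of the weights of $y_a$ and $y_c$, and give $\nu_e$ weight $2$. Let $\omega$ be the sum of all weights. Let $\mathcal E$ be the Euler operator that multiplies each monomial by its weighted degree. Every square in $\Phi$ and $\Psi$ is weighted homogeneous, and $\Omega$ is a sum of nonnegative quartic monomials. Thus $Z=\Phi+\Psi+\Omega$ satisfies $\mathcal EZ\ge4Z$.

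Set $\delta'=(8n'+2)\delta$, and choose $\delta$ with $\delta\omega\le\mu$ and $2^{m+4}\delta'\le\mu/2$. Let $Y=\max\{1,\|y\|_\infty\}$. Since $\|\nu\|_\infty\le Y^2+\sqrt\Psi$,
\begin{equation}\label{eq:euler}
4Z\le|\ip x{\nabla G(x)+b}|+\mu(Y^2+\sqrt\Psi).
\end{equation}
Using $|\ip x{\nabla G}|\le4\Gamma Y^4$ and $\sqrt\Psi\le1+\Psi$, we get $Z\le2\Gamma Y^4+\beta Y/3$.

The square that starts at a largest coordinate gives $\Phi\ge M(Y^2-Y)^2$. If $Y\ge2$, then $\Phi\ge MY^4/4$, and hence $Y^3\le\beta/(6\Gamma)$. For $\beta\ge\Gamma$ we conclude that $Y\le2(\beta/\Gamma)^{1/3}$. Together with $|F|\le\Gamma Y^4+Z$, this proves (ii).

Now let $\beta\le\Gamma$. Then $Y<2$ and $Z\le33\Gamma$, so
\begin{equation}\label{eq:res}
|y_{i,l}^2-y_{i,l+1}|\le\mu/4,\qquad Y\le1+\mu/4,\qquad\|\nu\|_\infty\le10\Gamma.
\end{equation}
These bounds do not depend on $D$. Choose $D$ so large that all partial derivatives of $\Omega$ are at most $\delta$ on this region. Then $|\partial_\nu\Psi|\le2\delta$. By the chain rule, $|\partial_{y_a}\Psi|\le8n'\delta$. Hence all partial derivatives of $G+\ip bx+\Phi$ are at most $\delta'$ in absolute value.

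\textbf{Transfer of stationarity.}
Fix $i$ and drop it from the subscripts. With $r_l=2M(y_l^2-y_{l+1})$ and $g=\partial_iG(x)+b_i$, we have
\begin{equation}\label{eq:chain}
|g+2y_0r_0|\le\delta',\qquad|2y_lr_l-r_{l-1}|\le\delta'\quad(1\le l\le m).
\end{equation}
Applying $\mathcal E$ to this chain alone gives a nonnegative number, so $2y_0^2r_0\ge-2^{m+2}\delta'$. Therefore $g\le\mu$ if $y_0\ge1/2$, and $g\ge-\mu$ if $y_0\le-1/2$.

Suppose next that $|y_0|\le1-\mu$. By \eqref{eq:res}, the quantity $1-|y_l|$ grows by a factor at least $5/4$ per step while it lies in $[\mu,1/2]$. Once $|y_l|\le1/2$, all later terms are at most $1/3$ in absolute value. Thus $|y_l|\le1$ for all $l$, and $|y_l|\le1/3$ for $l\ge l_0$. Since $|r_m|\le M$, \eqref{eq:chain} yields
\[
|r_0|\le2^{l_0}(2/3)^{m-l_0}M+2^m\delta',\qquad\text{and so}\qquad|g|\le\mu.
\]
Projection moves each coordinate by at most $\mu/4$. It changes $G$ by at most $8\Gamma\mu$, and $\nabla G$ by at most $12\Gamma\mu$ in $\ell_1$ norm. Hence $\bar x$ is $\eta$-KKT. The value estimate follows from $F=G(x)+Z$ and \eqref{eq:euler}.\qed

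\subsection{Proof of Lemma~\ref{l:circuit}}\label{p:circuit}
\textbf{An arithmetic circuit with bounded values.}
We first approximate $P$ in $C^1$ by a circuit with gates $+,\times$ and rational constants. Rescale the domain to $[1/4,3/4]^r$. Let $\Delta=2^{-b}$, where $b$ is at least the input length. Call a quantity \emph{negligible} if it is at most $2^{\mathrm{poly}(b)}(3/4)^{2^{b-1}}$.

The odd map $A$ preserves $[-1,1]$, where $0\le A'\le3/2$. On $[0,1]$ it satisfies $1-A(t)\le\frac32(1-t)^2$ and $A'(t)\le3(1-t)$. On $[0,1/2]$ it satisfies $A(t)\ge11t/8$. Write $A^{[j]}$ for its $j$th iterate. Then $A^{[b]}-\operatorname{sign}$ and its derivative are negligible for $1/2\le|t|\le1$. The same holds for $A^{[4b]}-\operatorname{sign}$ when $\Delta/4\le|t|\le1$.

Each sine or cosine below can be written as $\cos(2^l\ell(u))$, with $l\le b$ and $\ell$ affine with bounded coefficients. We replace it by a circuit: take a Taylor polynomial of $\cos\ell$, scale it into $[-1,1]$, and apply $t\mapsto2t^2-1$ a total of $l$ times. Polynomial size suffices for $C^1$ error at most $\Delta/4$.

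For $e\in\{0,1\}^r$, consider the grid $\Delta(\mathbb Z^r-e/2)$. Call $e$ \emph{good} at $u$ if every $u_i+e_i\Delta/2$ has distance at least $\Delta/8$ from $\Delta\mathbb Z$. The numbers
\[
\tfrac12\big(1-A^{[4b]}(\sin(2^l\pi(u_i+e_i\Delta/2)))\big),\qquad1\le l\le b,
\]
lie in $[0,1]$. For good $e$, they equal the binary digits of the index of the cell containing $u$, up to negligible errors in value and gradient.

Feed them to a Boolean circuit that outputs the first-order Taylor polynomial of $P$ at a point of that cell in the domain, with coefficients accurate to $\Delta^2$. Replace each NAND gate by $1-xy$, which preserves $[0,1]$, and evaluate the resulting affine function at $u$. Call the result $P_e(u)$. Its value and gradient are always bounded by $2^{\mathrm{poly}(b)}$. For good $e$,
\[
P_e-P=O(\Delta^2),\qquad\nabla P_e-\nabla P=O(\Delta),
\]
with constants depending on the bounds for $P$ but not on $b$.

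Put $w_0(t)=\frac12(1-A^{[b]}(\cos(2\pi t/\Delta)))$, $w_1=1-w_0$, and $W_e=\prod_iw_{e_i}(u_i)$. These weights are nonnegative, sum to one, and have gradients $O((3/2)^b/\Delta)$. If $e$ is not good, $W_e$ and $\nabla W_e$ are negligible. For $\widetilde P=\sum_eW_eP_e$ we have
\[
\nabla\widetilde P-\nabla P=\sum_e\big[(P_e-P)\nabla W_e+W_e(\nabla P_e-\nabla P)\big].
\]
Thus $\widetilde P$ approximates $P$ in $C^1$ within $O((3/4)^b)$ plus a negligible term. A polynomially bounded $b$ makes the combined value and gradient error at most $\eta/2$. All gate values on the domain are bounded by a computable number $\Lambda$ of polynomial bit length.

\textbf{Penalizing the gates.}
Divide the $m$ gate values by $2\Lambda$. The circuit becomes $z_i=q_i(u,z_1,\dots,z_{i-1})$, where each $q_i$ is affine or a multiple of a product of two earlier variables. The exact values lie in $[-1/2,1/2]$, and the output is $2\Lambda z_m$. Define the admissible polynomial
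\[
G=2\Lambda z_m+\sum_{i=1}^m\gamma^{i-m-1}r_i^2,\qquad r_i=z_i-q_i,
\]
and take $\eta'=\gamma$. Below, $O(\cdot)$ hides factors $2^{\mathrm{poly}}$ independent of $\gamma$.

On the box, $\gamma^{m+1-i}\partial_{z_i}G=2r_i+O(\gamma)$. Suppose the variables before $z_i$ are close enough to their exact values that $|q_i|\le3/4$. If $r_i>0$, then $z_i>-3/4$, and the KKT condition gives $r_i=O(\gamma)$. The case $r_i<0$ is symmetric. Errors grow by a factor at most $2^{\mathrm{poly}}$ through the whole circuit. For small enough $\gamma$, induction shows that all $z_i$ are within $O(\gamma)$ of their exact values. In particular, they are interior and $|\partial_{z_i}G|\le\gamma$.

The numbers $\lambda_i=-2\gamma^{i-m-1}r_i$ therefore satisfy
\[
\lambda_i=2\Lambda\mathbf 1_{i=m}+\sum_{j>i}\lambda_j\partial_{z_i}q_j+O(\gamma),\qquad
\nabla_uG=\sum_i\lambda_i\nabla_uq_i.
\]
This is the chain rule for $\nabla\widetilde P$, with errors $O(\gamma)$. Hence $\lambda_i=O(1)$ and $\nabla_uG=\nabla\widetilde P+O(\gamma)$. The penalty equals $-\frac12\sum_i\lambda_ir_i=O(\gamma)$, so $G=\widetilde P+O(\gamma)$. Take $\gamma$ small enough.\qed

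\subsection{Proof of Lemma~\ref{l:stair}}\label{p:stair}
Add an active node $0$ with $S(0)=1$. For $1\le u\le J$, let $\sigma_u=u/(2J)$ and $b_u(\sigma)=(1-16J^2(\sigma-\sigma_u)^2)_+^2$. At most one $b_u$ is nonzero at any point. Define
\[
P_0=0,\qquad P_v=1-5v\sum_{u\ge v,\ u\text{ active}}b_u\quad(1\le v\le J).
\]
Since $J$ is inactive, $P_J=1$. Set $g_{3v}=P_v$. If $v<J$ is inactive, set $g_{3v+1}=g_{3v+2}=P_v$. If $v$ is active and $w=S(v)$, set
\[
g_{3v+1}=(\sigma-\sigma_w)^2-5v-4,\qquad g_{3v+2}=160J^3(\sigma-\sigma_w)^2-5v-4.
\]
For $0\le j<3J$ and $\theta\in[0,1]$, let
\[
h(j+\theta,\sigma)=g_j(\sigma)+(3\theta^2-2\theta^3)\big(g_{j+1}(\sigma)-g_j(\sigma)\big)-\frac{j+\theta}{3J}.
\]
Values and gradients agree at $\tau=0$ and $\tau=3J$. So $h$ extends to an efficiently smooth periodic function.

If $g_{j+1}\le g_j$, then $\partial_\tau h\le-1/(3J)$ on $[j,j+1]$. This covers all three steps for inactive $v$, and the first step for active $v$. If $w=S(v)$ is also active, it covers the third step, because
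\[
P_{v+1}\le1-5(v+1)\big(1-32J^2(\sigma-\sigma_w)^2\big)\le g_{3v+2}.
\]
In the second step, $h(\tau,\cdot)$ is a quadratic centered at $\sigma_w$ with leading coefficient at least one. A $\kappa$-KKT point has $|\sigma-\sigma_w|\le\kappa/2$, so $\partial_\tau h\le60J^3\kappa^2-1/(3J)\le-\kappa$. The only remaining case is the third step with $v$ active and $S(v)$ inactive. Then $v\ne0$, and $v$ is a solution.\qed

\subsection{Proof of Lemma~\ref{l:host}}\label{p:host}
Averaging grid values of $\varphi$ with quadratic B-splines gives an efficiently smooth $\psi:[-1,1]^r\to[-1/2,1/2]^r$ with $\|2\Lambda_0\psi(\alpha)-\varphi(2T\alpha)\|\le\eta/10$. Let $\chi$ be a $C^{1,1}$ piecewise polynomial step, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. Put
\[
\eta_1=\frac{\eta}{100\Lambda_0},\qquad w=\frac\eta{100T},\qquad\omega=\frac{4\Lambda_0T}{\epsilon_0\kappa},
\]
with $\epsilon_0>0$ small enough. For $u=(\alpha,\zeta,\sigma)\in[-1,1]^{3r}$, let $\ell_i=\chi((\psi_i(\alpha)-\zeta_i)/\eta_1)$ and
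\[
P(u)=wT\|\alpha\|^2+\epsilon_0\sum_{i=1}^r\big[\ell_i\,h(\omega\zeta_i,\sigma_i)+(1-\ell_i)\,h(-\omega\zeta_i,\sigma_i)\big].
\]
Apply Lemma~\ref{l:circuit} to $P$, and then Lemma~\ref{l:box} with $\Gamma\ge6\Lambda_0T$. Define $L\xi=2\Lambda_0\zeta-w\alpha$ in terms of the corresponding coordinates of $\xi$. Then $b=L^\top t$ is supported on $(\alpha,\zeta)$, and $\|b\|_1\le6\Lambda_0\|t\|$.

Let $\eta_2=\epsilon_0\kappa$. Choose the accuracies of the two lemmas so that, when \eqref{eq:host} holds and $\|b\|_1\le\Gamma$, the projected point $u$ is within $\eta_2$ of the unprojected one, is $\eta_2$-KKT for $P+\ip b\cdot$, and satisfies
\begin{equation}\label{eq:value}
|F(\xi)|\le|P(u)|+\|\nabla P(u)+b\|_1+\eta_2.
\end{equation}

\textbf{Part (a).}
The $\alpha$-gradient of $P+\ip b\cdot$ is $w(2T\alpha-t)+O(\epsilon_0)$, and its $\sigma$-gradient is $O(\epsilon_0)$. The constants are independent of $\epsilon_0$. Since $\|t\|\le T$, the KKT conditions force $\alpha=t/(2T)+O(\epsilon_0)$.

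Suppose $\zeta_i\le\psi_i(\alpha)-\eta_1$. Then $\ell_i=1$, $\nabla\ell_i=0$, and $\sigma_i$ is $\kappa$-KKT for $h(\omega\zeta_i,\cdot)$. Unless Lemma~\ref{l:stair} yields an \Iter{} solution,
\[
\partial_{\zeta_i}P+2\Lambda_0t_i\le-\epsilon_0\omega\kappa+2\Lambda_0T=-2\Lambda_0T.
\]
This contradicts the KKT condition, since $\zeta_i\le1/2$. The case $\zeta_i\ge\psi_i(\alpha)+\eta_1$ is symmetric, using $h(-\omega\zeta_i,\cdot)$.

Thus $\|\zeta-\psi(\alpha)\|_\infty\le\eta_1$, which gives $\|L\xi-\varphi(t)\|\le\eta/5+O(\epsilon_0)$. Both $\alpha$ and $\zeta$ are interior, so $\|\nabla P+b\|_1=O(\epsilon_0)$. By \eqref{eq:value}, $|F(\xi)|\le\eta/25+O(\epsilon_0)$.

\textbf{Part (b).}
Suppose $\|b\|_1\le\Gamma$. Then $\|L\xi\|\le12\Lambda_0$, $|P|\le1$, and
\[
\|\nabla P\|_1\le1+16\Lambda_0T\sup|\partial_\tau h|/\kappa.
\]
Use \eqref{eq:value} and $T\le\|t\|$. If $\|b\|_1\ge\Gamma$, use Lemma~\ref{l:box}(ii). In both cases we may take $\Lambda_1$ to be an absolute constant times $\Lambda_0^2(1+\sup|\partial_\tau h|/\kappa)$.\qed

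\section{Proof of Theorem~\ref{t:member}}\label{p:member}
We may assume $\epsilon<1$. For rational $x\ne0$, the number $\|\grad p(x/\|x\|)\|^2$ is rational, so solutions can be verified.

\textbf{Membership in $\PLS$ and $\CLS$.}
Let $\Lambda\ge1$ bound the Hessian of $x\mapsto p(x/\|x\|)$ on $\|x\|\ge1/2$. The states are the points of a fine grid with $3/4\le\|x\|\le5/4$. From a state that is not a solution, normalize, take a Riemannian gradient step of size $1/\Lambda$, normalize again, and round. For a fine enough grid, $p(x/\|x\|)$ decreases by at least $\epsilon^2/(4\Lambda)$. Its value to accuracy $\epsilon^2/(20\Lambda)$ is therefore a local search potential whose local optima are solutions. For odd $N$, Facts~\ref{f:hairy} and~\ref{f:qp} now give membership in $\CLS$.

\textbf{Membership in $\PPA$.}
We use simplicial path following, as in \cite{pap}. For odd $k$, the field
\[
V(x)=\|x\|^2\nabla p(x)-kp(x)x=\|x\|^{k+1}\grad p(x/\|x\|)
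\]
is even and orthogonal to $x$. Let $\Sigma=\partial[-1,1]^N$ and $\Theta(x,t)=(1-t)x+tV(x)$. Give $\Sigma\times[0,1]$ a Freudenthal triangulation so fine that $\Theta$ varies by at most $\epsilon/4$ on each simplex. It induces a centrally symmetric triangulation of $\Sigma$.

Call an $N$-simplex \emph{terminal} if the convex hull of its vertex values contains $0$. At each of its vertices,
\[
(1-t)^2\|x\|^2+t^2\|V(x)\|^2\le\epsilon^2/16,
\]
so $x$ is a solution.

The vertex values have a common denominator of polynomial bit length. By Cauchy's root bound, for small enough $\gamma$ the vector $c=(1,\gamma,\dots,\gamma^{N-1})$ is not in the span of any $N-1$ of them. Call an $(N-1)$-simplex a \emph{door} if the cone of its vertex values contains $c$. In a nonterminal $N$-simplex, the nonnegative weights representing $c$ form either the empty set or a bounded segment with endpoints on two distinct facets. Such a simplex therefore has zero or two doors.

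Join two doors if they belong to the same nonterminal simplex. Also join each door in $\Sigma\times\{1\}$ to its antipode, which is a door because $V$ is even. This graph has degree at most two, and neighbors are computable in polynomial time. There is exactly one door in $\Sigma\times\{0\}$, and it is computable. Either it lies in a terminal simplex, or it is a leaf. Every other leaf lies in a terminal simplex. This is a reduction to the defining problem of $\PPA$.\qed

\section{Proof of Theorem~\ref{t:cls} for odd order}\label{p:cls}
Apply Lemma~\ref{l:box} to a quadratic from Fact~\ref{f:qp}, with $b=0$ and all $B_{il}=1$. After dividing by $K$ and dropping the constant, $F=\|\xi\|^4+C_1+C_2+C_3$, where $C_l$ is homogeneous of degree $l$. On $\R\times\R^d$ define
\[
p(x_0,x)=\tfrac83x_0^3+4x_0\|x\|^2-\sum_{l=1}^3s^{4-l}x_0^{3-l}C_l(x),\qquad\epsilon=s^4.
\]
On the sphere, the first two terms equal $\frac83A(x_0)$.

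Let $(x_0,x)$ be a unit solution. Since $p$ is odd, we may assume $x_0\ge0$. We have $\|x_0\nabla_xp-x\,\partial_0p\|\le\|\grad p\|$. With $\xi=x/s$, this says
\[
\Big\|4\|\xi\|^2\xi+\sum_{l=1}^3x_0^{4-l}\nabla C_l(\xi)-s^2\xi\sum_{l=1}^2(3-l)x_0^{2-l}C_l(\xi)\Big\|\le s.
\]
Since $s\|\xi\|\le1$, both sums contribute $O(1+\|\xi\|^2)$, with constants independent of $s$. Thus $\xi=O(1)$, $x_0=1-O(s^2)$, and $\nabla F(\xi)=O(s)$. For small enough $s$, Lemma~\ref{l:box} gives a KKT point. The dimension $d+1$ can have either parity.\qed

\section{Proof of Theorem~\ref{t:pls}, and of Theorem~\ref{t:cls} for even order}\label{p:pls}
We work in $\mathbb K^n$ with $n=3d$. We take $\mathbb K=\R$ for Theorem~\ref{t:cls} and $\mathbb K=\C\cong\R^2$ for Theorem~\ref{t:pls}.

\textbf{The base form.}
Split $\{1,\dots,n\}$ into three consecutive blocks of size $d$. Let $S_j$ be the block that cyclically follows the block of $j$. Define a symmetric matrix by $a_{ij}=a_{ji}=j$ if $i\in S_j$, and $a_{ij}=(i+j)/2$ if $i,j$ lie in the same block. Let
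\[
p_0(z)=\sum_{i,l}a_{il}u_iu_l,\qquad u_i=|z_i|^2.
\]
All of $S_j$ lies on one side of $j$. Let $\sigma_j=\pm1$ be the sign of $i-j$ for $i\in S_j$. Then the matrix $B^j=(\sigma_j(a_{il}-j))_{i,l\in S_j}$ has entries at least one.

\textbf{Local models.}
For $\mathbb K=\R$, obtain $F_j$ from Lemma~\ref{l:box}, applied to the hard quadratic and $B^j$, and set $L_j=0$. For $\mathbb K=\C$, obtain $F_j,L_j$ from Lemma~\ref{l:host} with $B^j$, $T=1$, $\eta=1/2$, and $\varphi(t)=(-t_2,t_1)/\max\{1,\|t\|\}$. With $t(\theta)=(\cos\theta,\sin\theta)$, consider
\[
K^{-1}\big(F_j(\xi)+\ip{t(\theta)}{L_j\xi}\big).
\]
In the complex case, extend this function to $\xi\in\C^d$ as follows. Keep $Q_{B^j}$, replace each cubic monomial $\xi_a\xi_b\xi_c$ by $\re(\xi_a\xi_b\bar\xi_c)$, evaluate the lower terms at $\re\xi$, and add $M'\|\im\xi\|^2$. In both cases, drop the constant and write the result as
\[
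\widehat F_j=Q_{B^j}(\xi)+\sum_{l=1}^3\widehat C_{j,l}(\theta,\xi),
\]
with $\widehat C_{j,l}$ homogeneous of degree $l$ in $\xi$.

If $\|\nabla_\xi\widehat F_j\|\le1$, pairing the gradient with $\xi$ bounds $\|\xi\|$ independently of $M'$. The imaginary components then give $\im\xi=O(1/M')$. Fix $M'$ large enough. Then, at every sufficiently accurate $\xi$-stationary point of $\widehat F_j$, the point $\re\xi$ satisfies the hypothesis of the lemma that defined $F_j$.

\textbf{The perturbed form.}
Write $z_j=r\zeta$ with $r\ge0$ and $|\zeta|=1$, and put $z_{S_j}=s\zeta\xi$ and $e^{\mathrm i\theta}=\zeta^2$. Define
\[
c_j=s^4\sum_{l=1}^3r^{4-l}\widehat C_{j,l}(\theta,\xi),\qquad p=p_0+\sum_j\sigma_jc_j,\qquad\epsilon=s^5.
\]
Each $c_j$ is a rational quartic form. To see this, write $w=z_{S_j}$. The terms with $l=3$ are multiples of $s\re(w_aw_b\bar w_c\bar z_j)$. Those with $l=2$ are $s^2$ times a quadratic form in $w\bar z_j$. Those with $l=1$ are multiples of $s^3\re(w_a\bar z_j)$ times $|z_j|^2$, $\re z_j^2$ or $\im z_j^2$.

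Below, $O(\cdot)$ hides factors polynomial in $n$ and the coefficients of the $\widehat F_j$. We first choose $\tau\le1/n$ small enough, and then $s$. Let $z$ be a unit solution. Then $\grad p_0(z)=O(s)$.

\textbf{Localization.}
The $i$th component of $\grad p_0$ is $4((au)_i-u^\top au)z_i$. Let $\tau_q=\tau(2n^2)^{-q}$. For some $0\le q\le n$, no $u_i$ lies in $[\tau_{q+1},\tau_q)$. Let $I=\{i:u_i\ge\tau_q\}$, which is nonempty.

Suppose $i=\min I<l=\max I$. For every $m\in I$ we have $a_{lm}\ge m\ge a_{im}$. The columns $m=i$ and $m=l$ together contribute at least $(l-i)\tau_q$ to $(au)_l-(au)_i$. The columns outside $I$ contribute at least $-n^2\tau_{q+1}$. Hence $(au)_l-(au)_i\ge\tau_q/2$, and $\|\grad p_0\|\ge\tau_q^{3/2}$. This is impossible for small enough $s$. So there is a $j$ with $u_i<\tau$ for all $i\ne j$.

\textbf{Reduction to the local model.}
Let $w=z_{S_j}$, and let $v$ consist of the coordinates outside $S_j\cup\{j\}$. Put $\varrho=s+\|w\|+\|v\|$, which is small by the choice of $\tau$. The form $\tilde p=p-j\|z\|^4$ has the same Riemannian gradient as $p$, and
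\[
\tilde p=2|z_j|^2\sum_{i\notin S_j\cup\{j\}}(a_{ij}-j)|z_i|^2+\sigma_j\big(Q_{B^j}(w)+c_j\big)+\mathcal R.
\]
In the sum, $|a_{ij}-j|\ge1/2$. The monomials of $\mathcal R$ are of three kinds.
\begin{itemize}
\item Those from $p_0$ have degree four in $(v,w)$ and degree at least two in $v$.
\item Those from $c_{j'}$ with $j\in S_{j'}$ have a factor $s$, involve only $z_j$ and $v$, and have degree at least two in $v$. Here we use that $F_{j'}$ has no pure cubes.
\item Those from the other $c_{j'}$ have a factor $s$, degree four in $(v,w)$, and degree at least one in $v$.
\end{itemize}
Therefore $\nabla_v\mathcal R=O(\varrho\|v\|+\varrho^4)$, $\nabla_w\mathcal R=O(\varrho\|v\|)$, and $\tilde p=O(\|v\|^2+\varrho^4)$.

The $v$-components of $\nabla\tilde p-4\tilde pz$ give $\|v\|\le O(\varrho\|v\|+\varrho^4)$, so $v=O(\varrho^4)$. The $w$-components then give
\[
\nabla_w(Q_{B^j}+c_j)=O(\varrho^5).
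\]
Since $\|\nabla Q_{B^j}(w)\|\ge4\|w\|^3$ and $\nabla_wc_j=O(s\varrho^2)$, we obtain $\varrho^3=O(s\varrho^2+\varrho^5)$. Thus $\varrho=O(s)$. It follows that $\xi=O(1)$, $r=1-O(s^2)$ and $\nabla_\xi\widehat F_j=O(s^2)$.

For $\mathbb K=\R$, Lemma~\ref{l:box} now yields a KKT point. The dimension $3d$ can have either parity, which completes the proof of Theorem~\ref{t:cls}.

For $\mathbb K=\C$, differentiate $p(e^{\mathrm i\phi}z)$ at $\phi=0$. This rotation fixes $p_0$, $r$ and $\xi$, and moves $\theta$ at speed two. The other $c_{j'}$ contribute $O(s^8)$, and the derivative is at most $\epsilon=s^5$ in absolute value. Hence
\[
K^{-1}\ip{t'(\theta)}{L_j\re\xi}=O(s).
\]
However, Lemma~\ref{l:host}(a) would give $\ip{t'(\theta)}{L_j\re\xi}\ge1/2$. For small enough $s$, the lemma must therefore return an \Iter{} solution.\qed

\section{Proof of Theorem~\ref{t:main}}\label{p:main}
Given a \Tucker{} instance and an \Iter{} instance, we construct a quintic form whose approximate eigenvectors solve one of them.

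\textbf{A hard field on $S^3$.}
Place the grid on $[-1,1]^2$ and identify the labels with $\pm1,\pm\mathrm i\in\C$. Interpolate linearly on a triangulation to obtain $\tau:[-1,1]^2\to\C$, which is odd on the boundary. On a triangle without opposite labels, $|\tau|\ge1/\sqrt2$. We may therefore assume $1/\sqrt2\le|\tau(0)|\le1$.

For $q\in\R^3$, put $|q|_*=\max\{|q_1|,|q_2|\}+|q_3|$. Define an efficient odd function $g=g_1+\mathrm ig_2$ on the unit ball by $g(0)=0$ and
\[
g(q)=|q|_*\,\tau\big((q_1,q_2)/|q|_*\big)/\tau(0)\qquad\text{for }q\ne0,\ q_3\ge0.
\]
Identify $x\in\R^4$ with the quaternion $x_1+x_2\mathbf i+x_3\mathbf j+x_4\mathbf k$. On $S^3$, with $g$ evaluated at $(x_1,x_2,x_3)$, set
\[
V(x)=x\big(g_1(\mathbf k-\mathbf j)+g_2\mathbf i-x_4(\mathbf j+\mathbf k)\big).
\]
This field is even and tangent, and $\|V\|^2=2g_1^2+g_2^2+2x_4^2$. Thus any point with $\|V\|\le1/10$ gives a \Tucker{} solution.

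Let $c(x)=x_1+x_2$. On the circle $x_1=x_2=0$ we have $g=x_3$, and multiplying out gives $V=1+\mathbf i=\grad c$. So the Lipschitz field $W=V-\grad c$ vanishes on this circle. Fix $\eta=10^{-3}$. For small enough $\rho$, the even tangent field $U=W/\max\{x_1^4+x_2^4,\rho\}$ satisfies
\begin{equation}\label{eq:U}
\|(x_1^4+x_2^4)U-W\|\le\eta\qquad\text{on }S^3.
\end{equation}

\textbf{The quintic.}
Apply Lemma~\ref{l:host} to $\varphi(t)=\min\{1,\|t\|\}\,U(t/\|t\|)$, with all $B_{il}=1$ and $T^2\ge(\Lambda_0+\Lambda_1)/\eta$. We get $L$, $\delta$ and $F=K\|\xi\|^4+\sum_{l=0}^3C_l$. Choose its dimension $d$ to be a large enough multiple of six. Theorem~\ref{t:pls} then provides a quartic form $H$ on $\R^d$ and a tolerance $\epsilon_H$, such that every solution of $(H,\epsilon_H)$ solves the \Iter{} instance. Scale both so that $\|H\|_1\le1$.

For $0<\gamma\le1/2$, put $F_\gamma=F+\gamma H$ and $Q(y)=K\|y\|^4+\gamma H(y)\ge\|y\|^4/2$. On $\R^4\times\R^d\times\R^d$ define the quintic form
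\[
p(x,y_1,y_2)=s^4\big(c(x)\|x\|^4+E_1+E_2\big),
\]
where, for $a\in\{1,2\}$,
\begin{equation}\label{eq:E}
s^4E_a=x_aQ(y_a)+\sum_{l=0}^3s^{4-l}x_a^{5-l}C_l(y_a)+s^3x_a^3\ip x{Ly_a}.
\end{equation}
We choose small positive parameters in the order
\[
\rho_1,\quad\gamma,\quad1/R,\quad\rho_2,\quad s,\quad\epsilon.
\]
The constants in $O(\cdot)$ are polynomial in $d$, $\Lambda_0$ and the coefficients of $F$ and $L$. They do not depend on these six parameters. We write $o(1)$ for a quantity bounded by a fixed positive power of $\epsilon$ times a factor determined before $\epsilon$.

Let $X=(x,y_1,y_2)$ be a unit solution from which no \Iter{} solution is obtained. With $\lambda=5p(X)$,
\begin{equation}\label{eq:eig}
\|\nabla p(X)-\lambda X\|\le\epsilon.
\end{equation}
Write $f_a=\nabla_xE_a$, and let $\mathbf e_a$ be the $a$th unit vector of $\R^4$.

\textbf{Step 1: two possible states.}
Call $a$ \emph{regular} if $\|y_a\|\le Rs|x_a|^{2/3}$, and \emph{singular} otherwise. For regular $a$, \eqref{eq:E} gives
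\begin{equation}\label{eq:crude}
f_a=O(R^4x_a^2),\qquad E_a=O(R^4|x_a|^3).
\end{equation}
For singular $a$, the $y_a$-components of \eqref{eq:eig} give
\[
\|x_a\nabla Q(y_a)-\lambda y_a\|\le O(|x_a|\|y_a\|^3/R)+\epsilon.
\]
Suppose $|x_a|\|y_a\|^3\ge R\epsilon$. Projecting orthogonally to $y_a$ gives $\gamma\|\grad H(y_a/\|y_a\|)\|=O(1/R)$. For large enough $R$, this solves $(H,\epsilon_H)$, which we excluded.

Thus $|x_a|\|y_a\|^3<R\epsilon$. By the definition of a singular index, $|x_a|\le\epsilon^{1/3}/s$. Every singular $a$ therefore satisfies
\begin{equation}\label{eq:sing}
x_a=o(1),\quad E_a=o(1),\quad f_a=s^{-4}Q(y_a)\mathbf e_a+o(1),\quad|\lambda|\|y_a\|=O(R\epsilon).
\end{equation}
By \eqref{eq:crude} and \eqref{eq:sing}, $\lambda=O(R^4s^4)$. For singular $a$, the $x_a$-component of \eqref{eq:eig} then gives $Q(y_a)=O(R^4s^4)$. Hence, in all cases,
\[
y_a=O(Rs),\qquad\|x\|=1-O(R^2s^2).
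\]
Put $\hat x=x/\|x\|$.

\textbf{Step 2: a regular index exerts the prescribed force.}
We claim that every regular $a$ satisfies
\begin{equation}\label{eq:force}
\|f_a-x_a^4U(\hat x)\|\le20\eta,\qquad|E_a|\le|x_a|/2.
\end{equation}
If $|x_a|\le\rho_2$, this follows from \eqref{eq:crude}. Otherwise put
\[
\xi=y_a/(sx_a),\qquad t=x/x_a,\qquad\vartheta=\nabla F_\gamma(\xi)+L^\top t.
\]
Since $\nabla_{y_a}p=s^3x_a^4\vartheta$, \eqref{eq:eig} gives $\vartheta=O(R^5s^2\rho_2^{-4})$. This is as small as we wish by the choice of $s$. Pairing $\vartheta$ with $\xi$ and using $Q(\xi)\ge\|\xi\|^4/2$ gives $\xi=O(|x_a|^{-1/3})$. By \eqref{eq:E} and the chain rule,
\begin{equation}\label{eq:envelope}
\begin{aligned}
E_a&=x_a^5\big(F_\gamma(\xi)+\ip t{L\xi}\big),\\
f_a&=x_a^4\Big(L\xi+\big(5F_\gamma(\xi)+4\ip t{L\xi}-\ip\xi\vartheta\big)\mathbf e_a\Big).
\end{aligned}
\end{equation}
In particular, $f_a$ and $E_a/x_a$ are $O(|x_a|^{8/3})$. This proves \eqref{eq:force} when $|x_a|\le\rho_1$.

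Now let $|x_a|>\rho_1$. Then $\xi=O(\rho_1^{-1/3})$. By the choice of $\gamma$ and $s$, we have $|\gamma H(\xi)|\le\eta$ and $|\ip\xi\vartheta|\le\eta$, and \eqref{eq:host} holds. We apply Lemma~\ref{l:host}. Since $\|t\|\ge1$ and $U$ is even, $\varphi(t)=U(\hat x)$, and this vector is orthogonal to $t$.
\begin{itemize}
\item If $\|t\|\le T$, then each of $\|L\xi-U(\hat x)\|$, $|F(\xi)|$ and $x_a^4|\ip t{L\xi}|$ is at most $\eta$.
\item If $\|t\|\ge T$, then $x_a^4(|F(\xi)|+\|t\|\|L\xi\|)\le\Lambda_1/T^2\le\eta$, and $x_a^4\|U(\hat x)\|\le\eta$.
\end{itemize}
In both cases \eqref{eq:envelope} gives \eqref{eq:force}.

\textbf{Step 3: a singular index exerts negligible force.}
Suppose $1$ is singular and $\|y_1\|\ge\sqrt\epsilon$. Then $\lambda=o(1)$ by \eqref{eq:sing}. As $\lambda=5p(X)$, we obtain
\[
x_2\|x\|^4+E_2=o(1).
\]
If $2$ is regular, the second bound in \eqref{eq:force} gives $x_2=o(1)$. If $2$ is singular, the same holds by \eqref{eq:sing}. In either case the first component of $f_2$ is $o(1)$, by \eqref{eq:crude} or \eqref{eq:sing}. The $x_1$-component of \eqref{eq:eig} now reads
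\[
\|x\|^4+s^{-4}Q(y_1)=o(1),
\]
which is impossible. The argument for index $2$ is symmetric. Thus every singular $a$ has $\|y_a\|<\sqrt\epsilon$ and $f_a=o(1)$. The first bound in \eqref{eq:force} therefore holds for both indices.

\textbf{Step 4: decoding.}
Project the $x$-components of \eqref{eq:eig} orthogonally to $x$ and divide by $s^4$. By \eqref{eq:force},
\[
\|x\|^4\,\big\|\grad c(\hat x)+(\hat x_1^4+\hat x_2^4)U(\hat x)\big\|\le40\eta+o(1).
\]
Together with \eqref{eq:U}, this gives $\|V(\hat x)\|\le1/10$. Hence $\hat x$ yields a \Tucker{} solution.

Every solution of $(p,\epsilon)$ therefore solves one of the two given instances. Facts~\ref{f:iter} and~\ref{f:tucker} show that $\Eig_5$ is hard for $\PPA\cap\PLS$, and Theorem~\ref{t:member} gives membership.\qed

\end{document}
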